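\documentclass[11pt]{article}
\usepackage{amsthm,amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\F}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sub}{\mathrm{sub}}

\title{Reflections in norming systems of linear equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A reflection of a linear system is a symmetry across which one can apply the Cauchy--Schwarz inequality. We prove that the reflections of any weakly norming system generate a group acting transitively on its variables. We use this to classify the norming and weakly norming systems of rank three and to show that some norming systems do not arise from any weakly norming hypergraph, settling problems of Cho, Conlon, Lee, Skokan and Versteegen. On the way, we prove the conjecture of Conlon and Lee that all weakly norming graphs and hypergraphs come from finite reflection groups. The method also proves the positive graph conjecture.
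\end{abstract}

\section{Introduction}

The standard proof that the Gowers uniformity norms~\cite{G01} satisfy the triangle inequality repeatedly splits a set of variables into two mirror-image halves and applies the Cauchy--Schwarz inequality. We show that such mirror symmetries are present in every system of linear equations that defines a norm.

An $m\times k$ \emph{linear system} of \emph{rank} $m$ is a matrix $L\in\F_q^{m\times k}$ with independent rows. For real-valued functions $f_1,\dots,f_k$ on $G=\F_q^n$, put
\[t_L(f_1,\dots,f_k)=\EE_{x\in G^k:\,Lx=0}\,f_1(x_1)\cdots f_k(x_k)\]
and $t_L(f)=t_L(f,\dots,f)$. The system is \emph{norming} if $|t_L(f)|^{1/k}$ is a norm for every $n$ and \emph{weakly norming} if $t_L(|f|)^{1/k}$ is. Cho, Conlon, Lee, Skokan and Versteegen~\cite{CCLSV} raised the following problem.

\begin{question}\label{q}
What is the structure of norming and weakly norming linear systems?
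\end{question}

They classified the systems of rank at most two and proved that the subsystems obtained by deleting one variable from a weakly norming system are all isomorphic. They left open the case of rank three, whether the automorphism group must be transitive, and whether every example comes from a weakly norming hypergraph.

For graphs, the question goes back to Lov\'asz and to Hatami~\cite{H10}. Conlon and Lee~\cite{CL} built weakly norming graphs and hypergraphs from finite reflection groups and conjectured that there are no others. Sidorenko~\cite{Sid} proved that weakly norming graphs are edge-transitive, and Coregliano~\cite{Cor} described the obstructions to the Conlon--Lee method.

Our main result, Theorem~\ref{thm:main}, says that however the variables of a weakly norming system are divided into two parts, some reflection exchanges a variable in one part with a variable in the other. The proof draws on Hatami's use of tensor powers, on Sidorenko's first-order perturbation, on second-order perturbations like those in~\cite{KMPW,LSch}, and on the even endomorphisms of positive graphs found in~\cite{ACHLL}. The new ingredient is an iteration that builds a reflection one transposition at a time. The sections are as follows.

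\begin{itemize}
\item In Section~\ref{sec:prelim}, we define reflections in a setting that covers both linear systems and partite hypergraphs.
\item In Section~\ref{sec:pos}, we show that positivity of $t_L$ in a pair of its arguments is always explained by a reflection.
\item In Section~\ref{sec:main}, we prove the main theorem, which gives transitivity in every rank.
\item In Section~\ref{sec:three}, we list all norming and weakly norming systems of rank three, over every finite field.
\item In Section~\ref{sec:hyper}, we prove that the weakly norming hypergraphs are exactly the reflection hypergraphs. This determines, in every rank, the systems that come from weakly norming hypergraphs.
\item In Section~\ref{sec:new}, we give weakly norming and norming systems that are not of this kind.
\item In Section~\ref{sec:graphs}, we deduce the positive graph conjecture of~\cite{ACHLL}.
\item In Section~\ref{sec:conc}, we describe what remains of Question~\ref{q}. In particular, we do not obtain a complete list of systems of rank four or more.
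\end{itemize}

\section{Preliminaries}\label{sec:prelim}

An \emph{equation} of $L$ is a vector $y$ in its row space, and the \emph{girth} is the least size $|y|$ of the support of a non-zero equation. We write $L_w$ for the $w$th column. The \emph{$r$-subdivision} $\sub_r(L)$ replaces each column $v$ by $r$ copies of $v$ and $r$ copies of $-v$. Systems are \emph{isomorphic} if they differ by row operations and a permutation of columns.

We use the following facts from~\cite[Sections 2 and 3]{CCLSV}. The triangle inequality for $t_L(|f|)^{1/k}$, respectively $|t_L(f)|^{1/k}$, holds for all $n$ if and only if
\begin{equation}\label{eq:holder}
|t_L(f_1,\dots,f_k)|\le\prod_w|t_L(f_w)|^{1/k}
\end{equation}
for all non-negative, respectively real-valued, functions. A weakly norming system has even girth and has $(1,\dots,1)$ as a solution. A norming system has $t_L(f)\ge0$ for all $f$. Finally,
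\begin{equation}\label{eq:fourier}
t_L(f_1,\dots,f_k)=\sum_{\xi\in\widehat G^m}\prod_w\widehat{f_w}(L_w^T\xi).
\end{equation}

Let $E=[k]$. A \emph{pattern} is a tuple $(V_1,\dots,V_d)$ of subspaces of $\F_q^E$. Write $V(G)$ for the set of $x\in G^E$ whose $n$ coordinate vectors lie in $V$. For a tuple $\f=(f_w)_{w\in E}$ of real-valued functions on $G^d$, put
\[t(\f)=\EE_{x^1\in V_1(G),\dots,x^d\in V_d(G)}\prod_{w\in E}f_w(x^1_w,\dots,x^d_w).\]
A linear system is the case $d=1$, $V_1=\ker L$. The form $t$ is multilinear, is multiplicative under tensor products, and equals $1$ when every $f_w=1$.

We treat two settings at once. In the \emph{weak setting} the \emph{admissible} functions are the non-negative ones, while in the \emph{signed setting} all real-valued functions are admissible. A pattern is \emph{H\"older} if $t(\f)\le\frac1k\sum_wt(f_w)$ for all tuples of admissible functions. By~\eqref{eq:holder}, weakly norming systems are H\"older in the weak setting and norming systems are H\"older in the signed setting.

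A map $\phi:E\to E$ is an \emph{endomorphism} if $x\circ\phi\in V_j$ for all $j$ and $x\in V_j$, and an \emph{automorphism} if it is also bijective. We write $\f\circ\phi=(f_{\phi(w)})_{w\in E}$.

Let $\sigma\ne\mathrm{id}$ be an involution of $E$, let $A$ consist of one element from each of its $2$-cycles and let $B=\sigma A$. The \emph{fold} $\phi_A$ agrees with $\sigma$ on $B$ and fixes everything else, and $\phi_B$ is defined symmetrically. We call $(\sigma,A)$ a \emph{reflection} if both folds are endomorphisms. Then $\sigma$ is an automorphism, since $x\circ\sigma=x\circ\phi_A+x\circ\phi_B-x$. This is the linear counterpart of the cut involutions of~\cite{CL}.

\begin{lemma}\label{lem:tags}
There are non-negative functions $\boldsymbol\delta=(\delta_w)_{w\in E}$ such that $t(\boldsymbol\delta\circ\phi)>0$ if $\phi$ is an endomorphism and $t(\boldsymbol\delta\circ\phi)=0$ otherwise.
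\end{lemma}

\begin{proof}
Take $n=k$, choose $z^j\in V_j(G)$ whose coordinate vectors span $V_j$, and let $\delta_w$ be the indicator of $(z^1_w,\dots,z^d_w)$. Then $t(\boldsymbol\delta\circ\phi)>0$ exactly when $z^j\circ\phi\in V_j(G)$ for all $j$.
\end{proof}

Fix $s$. A \emph{test} is a tuple $T=(h_1,\dots,h_s,f)$ of real-valued functions on a common domain, with $f$ admissible. A \emph{monomial} is a functional $T\mapsto t(\f)$ in which each $f_w$ is a prescribed entry of $T$.

\begin{lemma}\label{lem:select}
Suppose that $\sum_ib_im_i\ge0$ on all tests, where the sum is finite and non-empty, the $m_i$ are monomials and $b_i>0$. For any test $T_0$, there is an $i$ maximising $|m_i(T_0)|$ such that $m_i\ge0$ on all tests.
\end{lemma}

\begin{proof}
We may assume that the $m_i$ are distinct. Tensoring a test with the constant function $1$ changes no monomial, so we may assume that they are distinct polynomials on the domain of $T_0$. They all equal $1$ at the all-ones test, so their squares are distinct non-zero polynomials. Hence there is a test $T_1$, arbitrarily close to $T_0$, at which the $m_i^2$ take distinct non-zero values. The index $i$ with the largest value also maximises $|m_i(T_0)|$. Given a test $T$, apply the hypothesis to $T\otimes T_1^{\otimes2N}$, divide by $m_i(T_1)^{2N}$ and let $N\to\infty$. This gives $m_i(T)\ge0$.
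\end{proof}

\section{From positivity to reflections}\label{sec:pos}

Let $\sigma$ be an involution of $E$, possibly the identity, with set of fixed points $R$. A tuple $\f$ of real-valued functions is \emph{$\sigma$-symmetric} if $f_w=f_{\sigma w}$ for all $w$ and the $f_w$ with $w\in R$ all equal one admissible function. We call $\sigma$ \emph{positive} if $t(\f)\ge0$ for all $\sigma$-symmetric $\f$. An involution \emph{extends} $\sigma$ if it has all the $2$-cycles of $\sigma$.

\begin{theorem}\label{thm:pos}
In the weak setting, every positive involution other than the identity extends to a reflection. In the signed setting, every positive involution extends to a reflection without fixed points.
\end{theorem}

There are two steps, which we apply alternately. The first turns positivity into an inequality of Cauchy--Schwarz type. The \emph{classes} of $\sigma$ are its $2$-cycles and the set $R$. Let $Z=E\setminus R$ in the weak setting and $Z=E$ in the signed setting. Let $\mathcal C$ be the set of endomorphisms $\phi$ that map each class into itself and have $|\phi^{-1}(w)|$ even for all $w\in Z$. Each $\phi\in\mathcal C$ is constant on every $2$-cycle.

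\begin{lemma}\label{lem:dom}
If $\sigma$ is positive, then there are a non-empty $\mathcal D\subseteq\mathcal C$ and positive weights $(p_\phi)_{\phi\in\mathcal D}$ with sum $1$ such that
\begin{equation}\label{eq:dom}
|t(\f)|\le\prod_{\phi\in\mathcal D}|t(\f\circ\phi)|^{p_\phi}
\end{equation}
whenever $f_w$ is admissible for all $w\in R$.
\end{lemma}

\begin{proof}
Let $N$ be even. Let $\zeta_w$ be independent uniform signs for $w\in Z$ and put $\zeta_w=1$ otherwise. At every position of a class $Q$, place the function $\sum_{w\in Q}\zeta_wf_w^{\otimes N}\otimes\delta_w$. The resulting tuple is $\sigma$-symmetric, so
\[P(\zeta):=\sum_\phi t(\boldsymbol\delta\circ\phi)\,t(\f\circ\phi)^N\prod_w\zeta_{\phi(w)}\ge0,\]
where $\phi$ runs over the endomorphisms mapping each class into itself. All coefficients of $P$ are non-negative and the identity contributes to that of $\prod_w\zeta_w$. Therefore
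\[t(\boldsymbol\delta)\,t(\f)^N\le\EE\Big[P(\zeta)\prod_w\zeta_w\Big]\le\EE\,P(\zeta)=\sum_{\phi\in\mathcal C}t(\boldsymbol\delta\circ\phi)\,t(\f\circ\phi)^N.\]
Thus $\mathcal C\neq\emptyset$ and, letting $N\to\infty$, we get $|t(\f)|\le\max_{\phi\in\mathcal C}|t(\f\circ\phi)|$.

Consider the vectors $\big(\log|t(\f\circ\phi)|-\log|t(\f)|\big)_{\phi\in\mathcal C}$, over all allowed $\f$ for which every logarithm is finite. Taking tensor products shows that this set of vectors is closed under addition, and we have just seen that it avoids the open negative orthant. Hence so do its rational convex combinations, and so does its convex hull. A separating hyperplane gives a probability vector $p$ having non-negative inner product with each of these vectors. Let $\mathcal D$ be its support. This proves~\eqref{eq:dom} outside the zero sets of finitely many non-zero polynomials, and the general case follows by continuity.
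\end{proof}

The second step differentiates~\eqref{eq:dom} at a case of equality.

\begin{lemma}\label{lem:extend}
In Lemma~\ref{lem:dom}, if some $\phi\in\mathcal D$ is not injective on $R$, then $\sigma$ extends to a positive involution with one more $2$-cycle.
\end{lemma}

\begin{proof}
Choose $i\in R$ with at least two preimages under some member of $\mathcal D$. Let $\f$ be $\sigma$-symmetric, with the function $f$ on $R$, and let $h$ be real-valued. For distinct $u,v\in R$, let $m_{uv}$ be the value of $t$ after replacing $f_u$ and $f_v$ by $h$. We claim that
\begin{equation}\label{eq:second}
\sum_{\phi\in\mathcal D}p_\phi\sum_{\{u,v\}\subseteq\phi^{-1}(i)}m_{uv}\ge0.
\end{equation}
By density, we may assume that $t(\f)>0$ and, in the weak setting, that $f>0$. Obtain $\f^\varepsilon$ by replacing $f_i$ with $f+\varepsilon h$. Since $\f\circ\phi=\f$ for $\phi\in\mathcal D$, each $t(\f^\varepsilon\circ\phi)$ is positive for small $|\varepsilon|$. So~\eqref{eq:dom} and the AM--GM inequality give
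\[t(\f^\varepsilon)\le\sum_\phi p_\phi\,t(\f^\varepsilon\circ\phi),\]
with equality at $\varepsilon=0$. The left side is affine in $\varepsilon$, so the coefficient of $\varepsilon^2$ on the right is non-negative. This is~\eqref{eq:second}. By Lemma~\ref{lem:select}, one of the $m_{uv}$ is non-negative for all $\f$ and $h$. That is, $\sigma$ stays positive when the $2$-cycle $(u\;v)$ is added.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pos}]
Take a maximal positive extension $\sigma$ and any $\phi\in\mathcal D$. By Lemma~\ref{lem:extend}, $\phi$ permutes $R$. In the signed setting its fibres are even, so $R=\emptyset$. Put $A=\phi(E\setminus R)$ and $B=\sigma A$. The fold $\phi_A=\phi^{k!}$ is an endomorphism, and it remains to treat $\phi_B$.

Fix $V=V_j$. All functions below depend only on their $j$th argument. For $X\subseteq E$, let $V_X$ consist of the vectors of $V$ supported on $X$, and regard $V_A$ as a subspace of $\F_q^A$. Define $\Delta:V\to\F_q^A$ by $(\Delta x)_a=x_a-x_{\sigma a}$. The vector $x-x\circ\phi_B$ equals $\Delta x$ on $A$ and vanishes elsewhere, so we must show that the inclusion $V_A\subseteq\Delta V$ is an equality. Note that $\Delta V=\Delta V_{A\cup B}$, since $\Delta x=\Delta(x-x\circ\phi_A)$.

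Take $n=k$ and $y\in G^A$ whose coordinate vectors span $V_A^\perp\subseteq\F_q^A$. Let $\chi$ be a non-trivial additive character of $\F_q$. For complex numbers $\theta_a$ of modulus one, put
\[f_a(x)=2\,\mathrm{Re}\big(\theta_a\chi(y_a\cdot x)\big)\quad(a\in A),\qquad f_w=\one_{\{0\}}\quad(w\notin A).\]
As a Laurent polynomial in the $\theta_a$, the quantity $t(\f)$ has coefficient $|V_A(G)|/|V(G)|$ at $\prod_a\theta_a$. So $t(\f)\ne0$ for some $\theta$, and then $t(\f\circ\phi)\ne0$ by~\eqref{eq:dom}. But $\f\circ\phi$ is $\sigma$-symmetric, so $t(\f\circ\phi)\ge0$ for every $\theta$. Its average over $\theta$ is therefore positive. This average is
\[\frac1{|V(G)|}\sum_{s\in\{\pm1\}^A}\ \sum_{x\in V_{A\cup B}(G)}\chi\Big(\sum_{a\in A}s_ay_a\cdot(x_a-x_{\sigma a})\Big).\]
Hence, for some $s$, the linear form inside $\chi$ vanishes on $V_{A\cup B}(G)$. Coordinatewise multiplication by $s$ then maps $V_A^\perp$ injectively into $(\Delta V)^\perp$. Thus $\dim V_A\ge\dim\Delta V$, as required.
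\end{proof}

\begin{corollary}
A linear system satisfies $t_L(f)\ge0$ for all $n$ and all real-valued $f$ if and only if it has a reflection without fixed points.
\end{corollary}

\begin{proof}
Necessity is the signed case of Theorem~\ref{thm:pos}, applied to the identity. Conversely, given such a reflection, $V=V^\sigma+V_A+V_B$, where $V=\ker L$ and $V^\sigma$ is its $\sigma$-fixed subspace. So $t_L(f)=\EE_{z\in V^\sigma(G)}\big(\EE_{x\in V_A(G)}\prod_{a\in A}f(z_a+x_a)\big)^2$.
\end{proof}

\section{The reflection theorem}\label{sec:main}

For distinct $u,v\in E$, let $M_{uv}(h,f)$ be the value of $t$ with $h$ at positions $u,v$ and $f$ elsewhere. A \emph{closeness function} is a function $c(u,v)=M_{uv}(h,f)$ with $f\ge0$, or a pointwise limit of such functions.

\begin{theorem}\label{thm:main}
Let a pattern be H\"older, let $c$ be a closeness function and let $\emptyset\ne U\subsetneq E$. Then some pair $(u,v)\in U\times(E\setminus U)$ maximising $|c(u,v)|$ is exchanged by a reflection. In the signed setting, the reflection may be chosen to have no fixed points.
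\end{theorem}

\begin{proof}
Let $f$ be admissible, and strictly positive in the weak setting, and let $h$ be real-valued. Place $f+\varepsilon h$ on $U$ and $f$ elsewhere. The H\"older property holds for small $|\varepsilon|$, with equality at $\varepsilon=0$. Write $D_u$ for the value of $t$ with $h$ at $u$ and $f$ elsewhere. Comparing first and second derivatives gives
\[\sum_{u\in U}D_u=\frac{|U|}k\sum_{u\in E}D_u,\qquad\sum_{u\in U}\sum_{v\in U\setminus\{u\}}M_{uv}\le\frac{|U|}k\sum_{u\in E}\sum_{v\ne u}M_{uv}.\]
The first relation is an identity in $f$. Differentiating it in the direction $h$ shows that the right side of the second equals $\sum_{u\in U}\sum_{v\ne u}M_{uv}$. Hence
\[\sum_{u\in U}\sum_{v\notin U}M_{uv}(h,f)\ge0,\]
and by continuity this holds for all admissible $f$. Apply Lemma~\ref{lem:select} with a test $T_0$ that approximates $c$ closely enough. We obtain a pair maximising $|c|$ for which the transposition $(u\;v)$ is positive. Theorem~\ref{thm:pos} extends it to a reflection.
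\end{proof}

Taking $U$ to be an orbit gives the following strengthening of~\cite[Corollary 4.6]{CCLSV}.

\begin{corollary}\label{cor:trans}
The reflections of a weakly norming system generate a group of automorphisms that is transitive on the variables. For a norming system, the reflections without fixed points suffice.
\end{corollary}

\section{Weakly norming systems of rank three}\label{sec:three}

Let $I$ be the $3\times3$ identity matrix, let $J$ be the system $x_1=x_2=x_3=x_4$ and let
\[K=\begin{pmatrix}1&0&0&1&1&0\\0&1&0&-1&0&1\\0&0&1&0&-1&-1\end{pmatrix}.\]
Up to sign, the columns of $K$ are the vectors $e_i-e_j$ with $0\le i<j\le3$, where $e_0=0$. Its equations are the vectors $(\lambda_i-\lambda_j)_{i<j}$, so its girth is three.

\begin{theorem}\label{thm:three}
A system of rank three is weakly norming if and only if it is isomorphic to $J$ or, for some $r\ge1$, to $\sub_r(I)$, $\sub_r(J)$ or $\sub_r(K)$. All of these are norming except the systems $\sub_r(K)$, none of which is.
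\end{theorem}

We first describe a reflection $(\sigma,A)$ of a system $L$ in terms of equations. For an equation $y$, let $y^A$ have entries $y_a$ at $a$ and $-y_a$ at $\sigma a$ for $a\in A$, and zeros elsewhere. Then $y^A\cdot x=y\cdot(x-x\circ\phi_B)=0$ for $x\in\ker L$, so $y^A$ is an equation. Applying this to the rows of $L$ gives a matrix $T$ with
\begin{equation}\label{eq:T}
TL_a=L_a,\quad TL_{\sigma a}=-L_a\quad(a\in A),\qquad TL_w=0\quad(\sigma w=w).
\end{equation}
The same holds with $B$ in place of $A$. If no column is zero, a \emph{series class} is a maximal set of variables with proportional columns.

\begin{lemma}\label{lem:series}
A series class $S$ lies inside $A$, lies inside $B$, is fixed pointwise by $\sigma$, or is \emph{reversed}, meaning that $\sigma$ acts on $S$ without fixed points and $L_{\sigma w}=-L_w$ for all $w\in S$.
\end{lemma}

\begin{proof}
If $S$ meets $A$, then $T$ fixes every column of $S$. By~\eqref{eq:T}, $S$ then has no fixed point, and $L_b=-L_{\sigma b}$ for $b\in S\cap B$. The symmetric statement for $B$ completes the proof.
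\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:three}]
By~\cite[Section 5]{CCLSV}, the systems $J$, $\sub_r(I)$ and $\sub_r(J)$ are norming, while $\sub_1(K)$, which comes from the $1$-subdivision of $K_4$, is weakly norming. For $\sub_r(K)$, take non-negative $f_{w,l}$ with $w\in[6]$ and $l\in[2r]$, and let $g_{w,l}\ge0$ be the $r$-fold convolution of $f_{w,l}$. By~\eqref{eq:fourier}, H\"older's inequality and then~\eqref{eq:holder} for $\sub_1(K)$,
\[t_{\sub_r(K)}\big((f_{w,l})\big)\le\prod_l\Big(\sum_\xi\prod_w|\widehat{g_{w,l}}(K_w^T\xi)|^2\Big)^{1/2r}\le\prod_{w,l}t_{\sub_1(K)}(g_{w,l})^{1/12r}.\]
Since $t_{\sub_1(K)}(g_{w,l})=t_{\sub_r(K)}(f_{w,l})$ and constant vectors are solutions, $\sub_r(K)$ is weakly norming.

Now let $L$ be weakly norming of rank three. By Corollary~\ref{cor:trans}, no column is zero and all series classes have the same size. On $G=\F_q$, take $h=\varepsilon(q\one_{\{0\}}-1)$ and $f=1+h$ with $\varepsilon>0$ small. By~\eqref{eq:fourier}, the resulting closeness function is
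\[c(u,v)=\sum_{y:\,y_uy_v\ne0}\varepsilon^{|y|},\]
summed over equations $y$. This is at most $\sum_{y:\,y_u\ne0}\varepsilon^{|y|}$, which by transitivity does not depend on $u$. Equality holds exactly when $u$ and $v$ lie in one series class.

Suppose that a series class $S$ has at least two elements. For every non-empty $U\subsetneq S$, Theorem~\ref{thm:main} gives a reflection exchanging an element of $U$ with one of $S\setminus U$, and this reflection reverses $S$. It follows that the columns of $S$ agree up to sign and split into opposite pairs. Thus $L$ is isomorphic to $M$ or to some $\sub_r(M)$, where the columns of $M$ represent distinct points of the projective plane. These points form a spanning set $\mathcal P$, which we identify with the set of series classes. The group generated by the reflections acts on $\mathcal P$ transitively and preserves collinearity. In particular, if $|\mathcal P|=4$, then no three points are collinear.

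Call a line \emph{long} if it contains at least three points of $\mathcal P$. Consider any reflection acting non-trivially on $\mathcal P$, and let $s\ge1$ be the number of classes inside $A$. The matrix $T$ is a projection onto the span of the columns in $A$. It kills $L_a+L_{\sigma a}$, which is non-zero when the class of $a$ lies inside $A$, so it has rank one or two.

Suppose that $T$ has rank one. Then $A$ is a single class $p$, and the points of $\mathcal P$ on the line $\ker T$ are all those other than $p$ and $\sigma p$. If $|\mathcal P|\ge5$, this line is long. By transitivity $p$ lies on a long line, which can only be the line through $p$ and $\sigma p$. The third point of that line then lies on two long lines, while $p$ lies on one. Hence $|\mathcal P|\le4$.

Suppose that $T$ has rank two. Let $\ell$ be its image, viewed as a line, and let $\ell'=\sigma\ell$. By~\eqref{eq:T}, $\mathcal P$ consists of $s$ points on $\ell\setminus\ell'$, their $s$ images on $\ell'\setminus\ell$, possibly a reversed class $o=\ell\cap\ell'$, and possibly a fixed class $z=\ker T$. If present, $z$ lies on neither line and is collinear with each pair $p,\sigma p$.

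If $s=1$, then $o$ is needed to span $\ell$, and $z$ is absent because it would give four points with three collinear. So $|\mathcal P|=3$. If $s=2$ and exactly one of $o,z$ is present, then it is the only point on two long lines, which is impossible. So for $s=2$ we have either four points, or six points forming the intersections of four lines in general position.

We claim that $s\ge3$ is impossible. If $o$ is present, it is the only point on two lines with at least four points. If only $z$ is present, it lies on $s$ long lines, while the other points lie on two. If neither is present, $\ell$ and $\ell'$ are the only long lines. The analysis above then shows that every reflection acting non-trivially on $\mathcal P$ exchanges them. On the other hand, the non-zero equations of least support are those vanishing on $\ell$ or on $\ell'$. So, for small $\varepsilon$, Theorem~\ref{thm:main} applied to one series class gives a reflection moving it to another point on the same line, a contradiction.

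It remains to determine the scaling of the columns of $M$. If $|\mathcal P|=3$, then $M$ is isomorphic to $I$, and $L\ne M$ because $L$ has a non-zero solution.

If $|\mathcal P|=4$, there is a relation $\sum_p\lambda_pM_p=0$ with all $\lambda_p\ne0$. In both cases producing four points, there is no reversed class and $s\le2$. Applying $T$ to the relation therefore gives $\lambda_p=\pm\lambda_{\sigma p}$. By transitivity, all $\lambda_p$ agree up to sign, so $L$ is isomorphic to $\sub_r(J)$ or, if $L=M$, to $J$, since $(1,1,1,1)$ is then a solution.

If $|\mathcal P|=6$, then, as four lines in general position are projectively unique, we may take the columns of $M$ to be $\lambda_{ij}(e_i-e_j)$. Since $L_a+L_{\sigma a}$ represents $z$, the third point on the line through $p$ and $\sigma p$, we again get $\lambda_p=\pm\lambda_{\sigma p}$. So $M$ is isomorphic to $K$ up to column signs. As $L$ has even girth, it is isomorphic to some $\sub_r(K)$. Finally, every reflection acting non-trivially on $\mathcal P$ fixes the class $z$ pointwise, so $L$ is not norming by Corollary~\ref{cor:trans}.
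\end{proof}

\section{Weakly norming hypergraphs}\label{sec:hyper}

Our hypergraphs are $d$-uniform, with no repeated edges or isolated vertices. Such an $H$, with $k$ edges, is \emph{weakly norming} if $t_H(|f|)^{1/k}$ is a norm on bounded symmetric measurable functions on $[0,1]^d$, where $t_H$ is the homomorphism density. Hatami's tensor power argument~\cite{H10} shows that this implies the analogue of~\eqref{eq:holder} for non-negative functions.

Let $W$ be a finite reflection group and let $W_1,\dots,W_d$ be subgroups generated by subsets of a fixed set of simple reflections. The associated \emph{reflection hypergraph} has vertex classes $W/W_1,\dots,W/W_d$ and edges $(wW_1,\dots,wW_d)$ for $w\in W$. Conlon and Lee~\cite{CL} proved that reflection hypergraphs are weakly norming. We prove the converse.

\begin{theorem}\label{thm:hyper}
Every weakly norming hypergraph is a reflection hypergraph.
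\end{theorem}

We use some standard facts from~\cite[Chapter 1]{Hum}. A closed chamber meets each orbit exactly once. The stabiliser of a point is generated by the reflections fixing it, and simple reflections suffice for a point of the closed fundamental chamber. A generating set of reflections that is closed under conjugation contains every reflection of the group. Also, if no reflecting hyperplane strictly separates two points of a finite set, then the set lies in a closed chamber, namely any one containing its sum.

A $d$-partite hypergraph with edge set $E$ defines a pattern: $V_j\subseteq\F_2^E$ is spanned by the indicators of the stars of the vertices in class $j$, where the \emph{star} of a vertex is the set of edges containing it. Then $t$ is the partite homomorphism density, and the endomorphisms are the maps induced by class-preserving homomorphisms.

\begin{lemma}\label{lem:partite}
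A weakly norming hypergraph has a $d$-partition whose pattern is H\"older in the weak setting.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the set of maps $V(H)\to[d]$ that are bijective on every edge. Applying Hatami's inequality to the indicators of the edges of $H$ shows that $H$ maps homomorphically to one edge, so $\mathcal K\ne\emptyset$. Let $t_\kappa$ be the form given by $\kappa\in\mathcal K$. A function on $G^d$ extends to a symmetric function on $([d]\times G)^d$ that vanishes unless all $d$ labels occur. For these extensions, Hatami's inequality gives
\[t_\kappa(\f)\le\prod_w\Big(\sum_{\lambda\in\mathcal K}t_\lambda(f_w)\Big)^{1/k}.\]
Choose $g>0$ at which distinct functionals $f\mapsto t_\lambda(f)$ take distinct values, and let $\kappa$ maximise $t_\kappa(g)$. Replace each $f_w$ by $f_w\otimes g^{\otimes N}$, divide by $t_\kappa(g)^N$ and let $N\to\infty$. We get $t_\kappa(\f)\le|\mathcal K|\prod_wt_\kappa(f_w)^{1/k}$, and taking tensor powers removes the constant.
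\end{proof}

From now on $H$ is $d$-partite and all maps preserve classes. Two vertices are adjacent if they share an edge. A \emph{mirror} is a pair $(\sigma,X)$, where $\sigma$ is an involutory automorphism of $H$ whose moved vertices form a disjoint union $X\cup\sigma X$, the set $X$ is non-empty and connected, and no edge meets both $X$ and $\sigma X$. It defines a reflection, with $A$ the set of edges meeting $X$.

Conversely, a reflection $(\sigma,A)$ permutes the stars in each class, so it acts on vertices. A star containing a fixed edge is invariant. So is a star containing both $a\in A$ and $b\in B$, since $\phi_A$ maps it into a star containing $a$ and $\sigma b$. Thus the moved vertices form $X\cup\sigma X$, where $X$ consists of those whose star lies in $A$. Each component of $X$ gives a mirror, by restricting $\sigma$ to that component and its image. Hence any pair of edges exchanged by a reflection is exchanged by a mirror, and any fold is a composite of folds of mirrors.

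Let $Q$ be the matrix indexed by $V(H)$ with the degrees on the diagonal and $-1/d$ times the codegrees elsewhere. It is strictly diagonally dominant, so it is positive definite, and its Neumann series shows that $C=Q^{-1}$ has non-negative entries. For a mirror $(\sigma,X)$, call $x\in\RR^{V(H)}$ \emph{odd} if $x\circ\sigma=-x$. Odd vectors are determined by their restrictions to $X$, and $Q$ acts on them as its principal submatrix $Q_X$. So
\begin{equation}\label{eq:odd}
C\text{ acts on odd vectors as }Q_X^{-1},\text{ all of whose entries are positive,}
\end{equation}
where positivity follows from the Neumann series and the connectedness of $X$.

Call $H$ \emph{foldable} if some composite of folds is constant on $E$. This is a form of the percolation condition of~\cite{CL}.

\begin{lemma}\label{lem:fold}
If the pattern of $H$ is H\"older in the weak setting, then $H$ is foldable.
\end{lemma}

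\begin{proof}
On $\RR^d$, let $f(x)=\exp(-\frac12\sum_jx_j^2+\frac1d\sum_{j<l}x_jx_l)$ and $h(x)=(1+\sum_jx_j)f(x)$. The product of $f$ over the edges of $H$ is proportional to the centred Gaussian density with covariance $C$. Approximating integrals by Riemann sums on grids of $2^n$ points and rescaling $h$, we see that
\[c(u,v)=1+\one_u^TC\one_v\]
is a closeness function, where $\one_u$ is the indicator of the vertex set of the edge $u$. It is positive and invariant under automorphisms. For a mirror and distinct $u,v\in A$, applying~\eqref{eq:odd} to $\one_v-\one_{\sigma v}$ gives
\begin{equation}\label{eq:images}
c(u,\sigma v)<c(u,v).
\end{equation}

Choose $N$ so that $k^2a^N<b^N$ for any two values $a<b$ of $c$, and put $\mathcal E(U)=\sum_{u\in U,v\notin U}c(u,v)^N$. Given $\emptyset\ne U\subsetneq E$, Theorem~\ref{thm:main} provides a mirror and an edge $e\in A$ such that $e,\sigma e$ maximises $c$ among the pairs separated by $U$. Put $g(u)=\one_U(u)-\one_U(\sigma u)$. Then
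\[\mathcal E(U)-\tfrac12\mathcal E(\phi_A^{-1}U)-\tfrac12\mathcal E(\phi_B^{-1}U)=\sum_{u,v\in A}g(u)g(v)c(u,\sigma v)^N.\]
Indeed, only pairs with one edge in $A$ and one in $B$ fail to cancel, and for these one expands $(\one_U(u)-\one_U(\sigma v))^2$ and uses $c(u,\sigma v)=c(v,\sigma u)$. The term $u=v=e$ is $c(e,\sigma e)^N$. If $g(u)g(v)<0$, then $U$ separates $u$ and $v$, so $c(u,\sigma v)<c(u,v)\le c(e,\sigma e)$ by~\eqref{eq:images}. The sum is therefore positive, and one of the two folds strictly decreases $\mathcal E$.

Iterating, we find for every $U$ a composite of folds $\psi$ with $\psi^{-1}U\in\{\emptyset,E\}$. Let $\rho$ be a composite of folds with smallest image. If $\rho$ is not constant, take $U$ to be one of its non-empty fibres. Then $\rho\circ\psi$ has a smaller image, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:hyper}]
By Lemmas~\ref{lem:partite} and~\ref{lem:fold}, it suffices to show that every foldable $H$ is a reflection hypergraph. We induct on the number of edges, a single edge being trivial. Otherwise, mirrors exist and the group $\Gamma$ they generate is edge-transitive.

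By~\eqref{eq:odd} and the Perron--Frobenius theorem, for each mirror the largest eigenvalue $\lambda_\sigma$ of $C$ on odd vectors is simple, with a unit eigenvector $\alpha_\sigma$ that is positive on $X$. Let $\lambda=\max_\sigma\lambda_\sigma$ and let $\mathcal U$ be the $\lambda$-eigenspace of $C$, which is $\Gamma$-invariant. If $\lambda_\sigma<\lambda$, then $\mathcal U$ has no non-zero odd vector, so $\sigma$ acts trivially on $\mathcal U$. If $\lambda_\sigma=\lambda$, call the mirror \emph{leading}. It then acts on $\mathcal U$ as the Euclidean reflection with root $\alpha_\sigma$. Thus $\Gamma$ acts on $\mathcal U$ as a finite reflection group $W$, and every reflection of $W$ comes from a leading mirror.

Let $\xi(v)$ be the orthogonal projection to $\mathcal U$ of the basis vector of the vertex $v$. The map $\xi$ is equivariant. For a leading mirror, $\langle\xi(v),\alpha_\sigma\rangle=\alpha_\sigma(v)$ is positive on $X$, negative on $\sigma X$ and zero elsewhere. So the fold of this mirror corresponds under $\xi$ to folding $\mathcal U$ across $\alpha_\sigma^\perp$. Moreover, the \emph{position} $(\xi(v_1),\dots,\xi(v_d))$ of any edge $(v_1,\dots,v_d)$ lies in a closed chamber. Fix one position $(z_1,\dots,z_d)$ and take a chamber containing it to be fundamental. By edge-transitivity, the positions are the tuples $(wz_1,\dots,wz_d)$. They are the edges of a reflection hypergraph $H_1$ with classes $Wz_1,\dots,Wz_d$. It has at least two edges, since a leading mirror moves $\xi(v)$ for $v\in X$.

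Let $H'$ have as its $j$th class the vertices $v$ in class $j$ with $\xi(v)=z_j$, and as its edges those with position $(z_1,\dots,z_d)$. There is a composite $\rho$ of folds of leading mirrors such that every $\xi(\rho v)$ lies in the closed fundamental chamber. Indeed, for $z$ in the open chamber, any composite maximising $\sum_v\langle z,\xi(\rho v)\rangle$ works, since otherwise folding across a wall would increase the sum. So $\rho$ is a homomorphism from $H$ to $H'$.

On the vertices of class $j$ with a given value of $\xi$, each fold of a leading mirror acts as a single element of $\Gamma$, and hence so does $\rho$. It therefore maps these vertices bijectively onto the $j$th class of $H'$. In the same way, it maps the edges with any given position bijectively onto $E(H')$. Thus $v\mapsto(\xi(v),\rho v)$ is an isomorphism from $H$ to the product $H_1\times H'$, whose classes and edge set are the Cartesian products of those of its factors. In particular, $H'$ has no isolated vertices and has fewer edges than $H$.

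Finally, $H'$ is foldable. On $H'$, the fold of a leading mirror agrees with an element of $\Gamma$, while the fold of any other mirror restricts to a fold of $H'$ or to the identity. Since $\Gamma$ permutes the mirrors by conjugation, induction on length shows that any composite of folds agrees on $H'$ with $\gamma\circ\psi$, where $\gamma\in\Gamma$ and $\psi$ is a composite of folds of $H'$. If the composite is constant on edges, so is $\psi$. Hence $H'$ is a reflection hypergraph by induction, and so is $H_1\times H'$, for the product of the two groups.
\end{proof}

\section{Norming systems that do not come from hypergraphs}\label{sec:new}

The system $L_H$ of a hypergraph $H$ has a variable for each edge, and its solution space is spanned by the indicators of the stars. It is weakly norming whenever $H$ is, and Section~9 of~\cite{CCLSV} asks whether all weakly norming systems have this form.

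\begin{theorem}
Over every finite field, there are a weakly norming $3\times84$ system and a norming $5\times126$ system, neither of which is isomorphic to $L_H$ for any weakly norming hypergraph $H$.
\end{theorem}

\begin{proof}
Both systems have the form $L=\sub_7(M)$, where $M$ has girth three and non-zero, pairwise non-proportional columns. For the first, take $M=K$ and use Theorem~\ref{thm:three}. For the second, let $M$ have row space $\{(a_i+b_j)_{i,j\in[3]}\}$. Then $t_L(f)$ is a positive multiple, depending only on $G$, of
\[\sum_{a,b\in\widehat G^3}\prod_{i,j}|\widehat f(a_i+b_j)|^{14},\]
which is positive for $f\neq0$. H\"older's inequality over the $14$ copies of each column, followed by~\eqref{eq:holder} for the weakly norming system $L_{K_{3,3}}$ and the functions $|\widehat{f_w}|^{14}$, proves~\eqref{eq:holder} for $L$ and all real-valued functions. So $L$ is norming.

Suppose that either system is $L_H$ with $H$ weakly norming. By Theorem~\ref{thm:hyper}, the edges of $H$ are the tuples $(wz_1,\dots,wz_d)$ for a finite reflection group $W$ and points $z_j$ of a closed chamber. Identify the variables with the orbit of $z=\sum_jz_j$. Folding across a reflecting hyperplane is a homomorphism of $H$. So each reflection of $W$ that moves some variable is a reflection of $L$, with $A$ and $B$ cut out by the open half-spaces.

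Let $S$ be the series class of $z$, so that $|S|=14$, and let $D$ be generated by the reflections of $W$ that reverse $S$. These are all the reflections in $D$ and they fix no point of $S$, so $D$ acts freely on $S$. Any two points of $S$ are strictly separated by a hyperplane of $W$, whose reflection reverses $S$ by Lemma~\ref{lem:series}. So a closed chamber of $D$ contains only one point of $S$, and $D$ is transitive on $S$. Thus $D$ is dihedral of order $14$, with roots spanning a plane $P$.

The pointwise stabiliser of $P^\perp$ in $W$ is a parabolic subgroup of type $I_2(m)$ with $7\mid m$. By the classification of finite reflection groups~\cite[Chapter 2]{Hum}, an edge labelled $m\ge6$ is a whole component of the Coxeter graph. Hence every root of $W$ lies in $P$ or $P^\perp$. The projection of $S$ to $P$ is a non-zero $D$-orbit, so it has points strictly on both sides of every line through the origin. Every reflection with root in $P$ therefore reverses $S$. We conclude that $W=D\times W'$, with $W'$ acting on $P^\perp$, and that the series classes are the $D$-orbits.

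Take an equation $y$ supported on exactly three series classes. Their projections to $P^\perp$ are three distinct points of one $W'$-orbit, so a reflection of $W'$ strictly separates two of them. Its sides $A$ and $B$ are unions of series classes, and one side, say $A$, contains exactly one of the three. Then $y^A$ is a non-zero equation supported on two series classes, although $M$ has girth three.
\end{proof}

\section{Positive graphs}\label{sec:graphs}

A graph $H$ is \emph{positive} if $t_H(f)\ge0$ for all bounded symmetric measurable $f:[0,1]^2\to\RR$. The following was conjectured by Antol\'in Camarena, Cs\'oka, Hubai, Lippner and Lov\'asz~\cite{ACHLL}; see~\cite{CLV,GW} for related progress.

\begin{theorem}
A graph is positive if and only if it is obtained by gluing two copies of a graph along the two copies of a possibly empty independent set.
\end{theorem}

\begin{proof}
For such a gluing, $t_H(f)$ is the integral of a square. Conversely, let $H$ be positive, with no isolated vertices without loss of generality. Let $t$ be its edge-decorated density, on symmetric functions of two variables from a finite set, and let $\delta_w$ be the indicator of the edge $w$ on $V(H)^2$. Then Lemma~\ref{lem:tags} holds, with endomorphisms meaning edge maps induced by homomorphisms. Lemmas~\ref{lem:select}, \ref{lem:dom} and~\ref{lem:extend} use only this, multilinearity, multiplicativity and $t(1)=1$, so they apply in the signed setting.

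As in the proof of Theorem~\ref{thm:pos}, we obtain a partition $E(H)=A\cup B$ and an endomorphism $\phi$ that fixes $A$ pointwise and maps $B$ bijectively to $A$, such that $t(\f)\ne0$ implies $t(\f\circ\phi)\ne0$. Let $\pi$ be a homomorphism inducing $\phi$. Passing to an idempotent power, we may assume that it fixes the set $V(A)$ of endpoints of edges in $A$ pointwise.

We claim that $\phi$ maps the star of each $y\notin V(A)$ onto the star of $v=\pi(y)$. Suppose that an edge $w'\ni v$ is missed. Take an edge $b\ni y$ and put $w=\phi(b)$. On the set $V(H)\times\{\pm1\}$, let $f_e$ be $\delta_e$ evaluated at the first coordinates, multiplied when $e\in\{w,w'\}$ by the sign of the argument whose first coordinate is $v$. The two signs at $v$ cancel, so $t(\f)>0$.

Now $t(\f\circ\phi)$ is a sum over the homomorphisms $\pi'$ inducing $\phi$. Let $y'$ be the endpoint of $b$ with $\pi'(y')=v$. If $y'=y$, no other edge at $y'$ maps to $w$ or $w'$, since the edges at $y$ lie in $B$. If $y'\ne y$, then $\pi$ and $\pi'$ differ at every vertex of the component of $y$, so all edges of that component have the same image and lie in $\{b,w\}$. The component cannot contain $w$, as it would then contain $w'$, which differs from $b$ because $v\notin b$. So it consists of $b$ alone. In both cases the sign at $y'$ occurs exactly once and averages to zero. Hence $t(\f\circ\phi)=0$, a contradiction.

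Put $S=V(A)\cap V(B)$. By the claim, $\pi$ maps $V(B)\setminus S$ into $V(A)\setminus S$. It does so injectively, since two vertices with the same image would have the same star and so be adjacent. Thus $\pi$ is an isomorphism from the graph $B$ to the graph $A$ fixing $S$ pointwise. An edge inside $S$ would lie in both $A$ and $B$, so $S$ is independent.
\end{proof}

\section{Concluding remarks}\label{sec:conc}

Section~\ref{sec:new} shows that reflection hypergraphs do not account for all weakly norming systems. A natural candidate for a full answer to Question~\ref{q} is that a system with a non-zero solution and at least one equation is weakly norming exactly when some composite of its folds is constant. We have not proved this. Theorem~\ref{thm:main} supplies reflections across every cut, but our proof of Lemma~\ref{lem:fold} also needs the strict inequality~\eqref{eq:images}, which has no analogue even for the equation $x_1+x_2+x_3=x_4+x_5+x_6$. The question from~\cite{CCLSV} of whether the equations of a weakly norming system are spanned by vectors with entries in $\{0,\pm1\}$ and equally many of each sign also remains open.

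\begin{thebibliography}{99}
\bibitem{ACHLL} O.~Antol\'in Camarena, E.~Cs\'oka, T.~Hubai, G.~Lippner and L.~Lov\'asz. Positive graphs. \emph{European J. Combin.}, 52:290--301, 2016.
\bibitem{CCLSV} S.~Cho, D.~Conlon, J.~Lee, J.~Skokan and L.~Versteegen. On norming systems of linear equations. arXiv:2411.18389.
\bibitem{CL} D.~Conlon and J.~Lee. Finite reflection groups and graph norms. \emph{Adv. Math.}, 315:130--165, 2017.
\bibitem{CLV} D.~Conlon, J.~Lee and L.~Versteegen. Around the positive graph conjecture. arXiv:2404.17467.
\bibitem{Cor} L.~N. Coregliano. Bigraph percolation problems. arXiv:2408.14257.
\bibitem{GW} F.~Garbe and F.~Wei. A characterization for spectral and trace positivity of matrix words. arXiv:2605.02314.
\bibitem{G01} W.~T. Gowers. A new proof of Szemer\'edi's theorem. \emph{Geom. Funct. Anal.}, 11:465--588, 2001.
\bibitem{H10} H.~Hatami. Graph norms and Sidorenko's conjecture. \emph{Israel J. Math.}, 175:125--150, 2010.
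\bibitem{Hum} J.~E. Humphreys. \emph{Reflection groups and Coxeter groups}. Cambridge University Press, 1990.
\bibitem{KMPW} D.~Kr\'al', T.~Martins, P.~P. Pach and M.~Wrochna. The step Sidorenko property and non-norming edge-transitive graphs. \emph{J. Combin. Theory Ser. A}, 162:34--54, 2019.
\bibitem{LSch} J.~Lee and B.~Sch\"ulke. Convex graphon parameters and graph norms. \emph{Israel J. Math.}, 242:549--563, 2021.
\bibitem{Sid} A.~Sidorenko. Weakly norming graphs are edge-transitive. \emph{Combinatorica}, 40:601--604, 2020.
\end{thebibliography}

\end{document}
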